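\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Proj}{Proj}
\DeclareMathOperator{\coh}{coh}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\ch}{ch}
\def\Oscr{\mathcal O}
\def\Cscr{\mathcal C}
\def\Hscr{\mathcal H}
\def\Wscr{\mathcal W}
\def\DD{\mathbb D}
\def\GG{\mathbb G}
\def\PP{\mathbb P}
\def\ZZ{\mathbb Z}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{corollary}[lemma]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[lemma]{Definition}
\newtheorem{step}{Step}
\theoremstyle{remark}
\newtheorem{remark}[lemma]{Remark}
\numberwithin{equation}{section}

\title{Points on noncommutative projective surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

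\begin{document}

\begin{abstract}
We show that a noncommutative projective surface satisfying standard finiteness conditions always has a point. Nothing is assumed about its singularities or its canonical class. For a Cohen-Macaulay surface of nonzero canonical degree we obtain more: either the function field is finite over its centre, or the surface contains a commutative curve, just as a Sklyanin plane contains an elliptic curve.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}
Our point of departure is the following description of the ideals of a Sklyanin algebra, due to De Naeghel and Van den Bergh. See also \cite{NS}.

\begin{theorem}\cite{DV}
Let $A$ be a three dimensional Sklyanin algebra whose associated automorphism has infinite order. Up to isomorphism and shift, the reflexive graded right ideals of $A$ are parametrized by a disjoint union of smooth affine varieties $D_n$ of dimension $2n$.
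\end{theorem}

The proof combines Serre duality with restriction to the elliptic curve formed by the points of the quantum plane. Serre duality holds for a very large class of graded rings \cite[Appendix A]{DV}, and so does the theory of Hilbert schemes \cite{AZ2}. The curve is another matter: it is found by writing down the relations and taking a determinant \cite{ATV}.

Points are equally indispensable for blowing up \cite{VdB2}, and they are a basic tool in the work around Artin's conjectural birational classification of surfaces \cite{Ar,SV}. Yet the general theorems about them take their existence as a hypothesis. Rogalski and Zhang map an algebra to the twisted coordinate ring of its point scheme \cite{RZ}. Chan uses a family of fat points to recognize birationally PI surfaces \cite{Ch}. Reichstein, Rogalski and Zhang describe the strongly noetherian projectively simple algebras which are generated in degree one and have a point module. They ask whether a projectively simple algebra can fail to have any finitely generated module of GK-dimension one \cite[\S2]{RRZ}.

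In this paper we prove that points exist. By a \emph{noncommutative projective surface} we mean $X=\Proj A$, where $A$ is a strongly noetherian connected graded domain of GK-dimension three, generated in degree one, with Hilbert polynomials and a well behaved dualizing complex. The precise conditions are in Definition \ref{surface}. The base field is uncountable and algebraically closed of characteristic zero. A \emph{point} is a simple object of $\coh(X)$ with constant Hilbert polynomial, and this constant is its \emph{multiplicity}.

\begin{theorem}\label{main}
Every noncommutative projective surface has a point. In other words, $A$ has a finitely generated graded module of GK-dimension one.
\end{theorem}

Recall that $A$ is \emph{projectively simple} if its nonzero graded ideals have finite codimension. For surfaces, Theorem \ref{main} answers the question of \cite{RRZ}, and it has the following consequence.

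\begin{corollary}\label{simple}
If $A$ is projectively simple then the function field of $X$ is finite over its centre.
\end{corollary}

Write the Hilbert polynomial of $A$ as $\alpha s^2+\beta s+\gamma$. For a commutative surface $-2\beta$ is the degree of the canonical class.

\begin{theorem}\label{curve}
Assume that $X$ is Cohen-Macaulay and that $\beta\neq0$. Then $X$ has infinitely many points of the same multiplicity, and at least one of the following holds.
\begin{enumerate}
\item The function field of $X$ is finite over its centre.
\item $A$ has a graded prime ideal $\mathfrak p$ such that $A/\mathfrak p$ has GK-dimension two.
\end{enumerate}
\end{theorem}

By \cite{AS1,AS2}, in the second case $\Proj A/\mathfrak p$ is an order over a commutative projective curve.

\begin{remark}
One cannot ask for points of multiplicity one, as nontrivial Azumaya algebras on commutative surfaces show. For $\beta=0$ we obtain a point, but we have not been able to prove the dichotomy of Theorem \ref{curve}.
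\end{remark}

Here is an outline of the proof. Suppose that points are scarce. We first prove a Bertini theorem: for generic $a\in A_m$, the module $A/aA$ defines a simple object $F$ of $\coh(X)$. This is in the spirit of the results of Bernstein and Lunts on generic differential operators \cite{BL}. However singular $X$ may be, $F$ has finite projective dimension, so we can control its deformations $G$.

For $s\gg0$ the spaces $\Ext^1(F,G(s))$ form a vector bundle, whose Chern classes vanish above its rank. These classes are polynomial in $s$, so they also vanish for $s=0$. But at $s=0$ one of them detects the locus $G\cong F$, as in the formulas of Ellingsrud--Str\o mme \cite{ES} and Markman \cite{Ma} for the diagonal of a moduli space. This is a contradiction, unless the contribution of $\Hom(F,G)$ is cancelled by that of $\Ext^2(F,G)$.

Cancellation can only occur when the canonical bimodule is numerically trivial. In that case we show, using valuations, that this bimodule has finite order. We then pass to the canonical cover. There the moduli spaces are smooth, as in Mukai's theorem \cite{Mu}, and the next Chern class yields the contradiction.

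\section{Preliminaries}
Throughout, $k$ is an uncountable algebraically closed field of characteristic zero. Modules are graded right modules unless we say otherwise, and a superscript $\circ$ refers to left modules. We use the notation of \cite{AZ1,DV}. Thus $\coh(X)$ is the category of finitely generated $A$-modules modulo finite dimensional ones, $\pi$ is the quotient functor, $\Oscr=\pi A$ and $H^i=\Ext^i(\Oscr,-)$. The functor $\tau$ takes the sum of the finite dimensional submodules, and $(-)'$ is the graded dual. We put $\underline M=\bigoplus_{s\in\ZZ}H^0(M(s))$.

\subsection{Surfaces}
\begin{definition}\label{surface}
Let $A$ be a connected graded algebra. We call $X=\Proj A$ a \emph{noncommutative projective surface} if the following hold on both sides.
\begin{enumerate}
\item[(S1)] $A$ is a domain generated in degree one, and $A\otimes C$ is noetherian for every commutative noetherian $k$-algebra $C$.
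\item[(S2)] $A$ satisfies $\chi$, and $\tau$ has finite cohomological dimension.
\item[(S3)] For $M\in\coh(X)$ the function $P_M(s)=\sum_i(-1)^i\dim_k H^i(M(s))$ on $\ZZ$ is a polynomial, and $h(s)=P_\Oscr(s)=\alpha s^2+\beta s+\gamma$ with $\alpha\ne0$.
\item[(S4)] Put $\dim M=\deg P_M$. Then $H^i(M)=0$ for $i>\dim M$, and $\dim_kH^i(M(-s))$ is at most a constant times $s^i$ for $s\gg0$.
\end{enumerate}
We say that $X$ is \emph{Cohen-Macaulay} if $H^1(\Oscr(-s))=0$ for $s\gg0$.
\end{definition}

Condition (S2) says that $A$ has a balanced dualizing complex $R$ \cite{VdB1}. Condition (S4) holds if $R$ is Auslander and Macaulay for GK-dimension \cite{YZ}. Conditions (S1), (S2) and (S4) are among those imposed on smooth surfaces in \cite{CN}.

For example, let $S$ be a strongly noetherian, Auslander regular, Cohen-Macaulay algebra, generated in degree one, with Hilbert series $(1-t)^{-n}$. Then every graded quotient domain of $S$ of GK-dimension three defines a surface. Here (S3) follows by taking finite free resolutions over $S$.

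Let $Q$ be the graded quotient ring of $A$. The \emph{function field} is $D=Q_0$. For $0\ne t\in A_1$ it is generated by $A_mt^{-m}$ when $m\gg0$ (compare \cite{AS1}). Indeed, if $A_{m+1}t^{-m-1}$ is not in the division algebra generated by $A_mt^{-m}$, then $\dim A_{m+1}\ge2\dim A_m$.

A \emph{curve} is an object of dimension one. It is \emph{pure} if it contains no point. If $\dim M\le1$, the \emph{multiplicity} $e(M)$ is the leading coefficient of $P_M$. In the category $\Cscr$ of objects of dimension $\le1$ modulo those of dimension zero, a curve $M$ has length at most $e(M)$. In particular $M$ has at most $e(M)$ nonisomorphic simple curves as subquotients.

\subsection{Regularity and Hilbert schemes}\label{hilb}
A finitely generated module $N$ is \emph{$n$-regular} if $R^i\tau(N)_s=0$ for all $i$ and all $s\ge n$. By (S2) this holds for $n\gg0$. If $N$ is $n$-regular and $M=M_{\ge n}$ is finitely generated, then a free resolution of $M$ gives
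\begin{equation}\label{compare}
\Ext^i_A(M,N)=\Ext^i(\pi M,\pi N).
\end{equation}

\begin{lemma}\label{density}
If $S\in\coh(X)$ is simple then the canonical map $\Oscr\to H^0(S)'\otimes S$ is an epimorphism. Hence $A_m\to\Hom_k(H^0(S),H^0(S(m)))$ is surjective for $m\gg0$.
\end{lemma}
\begin{proof}
We have $\End(S)=k$. So a proper subobject of $H^0(S)'\otimes S$ is killed by the map to $S$ given by some $0\neq v\in H^0(S)$. The composition of that map with the canonical map is $v$, which is nonzero.
\end{proof}

By \cite[Theorem E4.3]{AZ2}, the graded quotients of a finitely generated module which have a given Hilbert function are parametrized by a projective scheme. We call it a \emph{Hilbert scheme}. At a quotient $N$ with kernel $K$ its tangent space is $\Hom_A(K,N)$. The obstructions to lifting the quotient lie in $\Ext^1_A(K,N)$, also when the ambient module varies in a flat family.

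Everything in this subsection remains true for a graded algebra containing $A$ and finite over it on both sides. Its Hilbert schemes are closed subschemes of those of $A$.

\subsection{Duality}
The functor $R\underline{\Hom}_A(-,R)$ is a duality between the bounded derived categories of finitely generated right and left modules, and it is isomorphic to $R\tau(-)'$ \cite{VdB1}. Its shift by $[-1]$ induces a duality $\DD$ between $D^b(\coh(X))$ and $D^b(\coh(X^\circ))$. The Hilbert function of $H^{-i}(\DD M)$ is eventually $s\mapsto\dim H^i(M(-s))$. By (S4), $\DD$ restricts to a duality between objects of dimension zero, and this duality preserves multiplicities.

\begin{lemma}\label{dual}
\begin{enumerate}
\item If $G$ is a pure curve then $\DD G=G^\vee[1]$, where $G^\vee$ is a pure curve with $P_{G^\vee}(s)=-P_G(-s)$. Moreover $H^0(G(s))=0$ for $s\ll0$.
\item Let $M$ be finitely generated and let $i>0$ be maximal with $R^i\tau M\ne0$. Then $(R^i\tau M)'$ has no nonzero finite dimensional submodule.
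\item Let $G$ be a curve, and let $G_0$ be its quotient by its largest subobject of dimension zero. For $0\ne a\in A_m$ there is an injection
\[
\Ext^2(\pi(A/aA),G)'\hookrightarrow\Hom(\pi(A/Aa),G_0^\vee(-m)).
\]
\end{enumerate}
\end{lemma}
\begin{proof}
(1) The object $T=H^0(\DD G)$ has dimension zero by (S4), and $\Hom(\DD G,T)=\Hom(\DD T,G)=0$. So $T=0$. For a left point $P$ we have $\Hom(P,G^\vee)=\Hom(G,\DD P[-1])=0$. The remaining claims are now clear.

(2) This module is the lowest cohomology of the dual of $M$. Hence a map to it from a shift of $k$ corresponds to an element of $\underline{\Ext}^{-i}_A(M,k)=0$.

(3) By (S4), the $\Ext^2$ is the cokernel of $a:H^1(G_0)\to H^1(G_0(m))$. Put $W=(\bigoplus_sH^1(G_0(s)))'$. The dual of the cokernel is $\Hom_A(A/Aa,W(-m))$. Now $\pi W=G_0^\vee$, and (2) applies to $W$.
\end{proof}

\subsection{From points to ideals}
The next lemma is related to the criterion in \cite{Ch}.

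\begin{lemma}\label{ideal}
Assume that the set $\Sigma$ of points of multiplicity $\mu$ is not empty. Let $J$ be the intersection of the annihilators of the modules $\underline P$ for $P\in\Sigma$.
\begin{enumerate}
\item If $J=0$ then $D$ is finite over its centre.
\item The ideal $J$ has infinite codimension. If $J\neq0$ and $\Sigma$ is infinite, then $A/J$ has a graded prime quotient of GK-dimension two.
\end{enumerate}
\end{lemma}
\begin{proof}
(1) Applying Lemma \ref{dual}(2) to $\underline P_{\ge n}$ for large $n$, we get $\underline P_sA_1=\underline P_{s+1}$ for all $s$. So the modules $\underline P_{\ge0}$ are quotients of $A^\mu$ with Hilbert function $\mu,\mu,\ldots$. Take their reduced closure in the Hilbert scheme. Let $M_1,\ldots,M_l$ be the fibres of the universal quotient at its generic points.

Since $\Sigma$ is stable under shift, an element killing every $(M_i)_0$ lies in $J$. Thus $A$ embeds in $\bigoplus M_i^\mu$, and some $M_i$ is not Goldie torsion. Let $V$ be its quotient by the Goldie torsion, and let $K$ be the residue field of the corresponding generic point. Nonzero homogeneous elements of $A$ act on $V$ by injective $K$-linear maps, and $\dim_KV_s\le\mu$. So they act bijectively in large degrees, and $D$ acts $K$-linearly on $V_s\neq 0$ for $s\gg0$. Hence $D$ is PI, and Kaplansky's theorem applies.

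(2) Every $P\in\Sigma$ is a quotient of $\pi(A/J)$. If $J\ne0$ this object has dimension at most one, and if $\Sigma$ is infinite it cannot have dimension zero. So $A/J$ has GK-dimension two, and so does its quotient by some minimal prime.
\end{proof}

\subsection{Surfaces without points}\label{nopoints}
Assume in this subsection that $X$ has no points. By duality neither has $X^\circ$. The objects of finite length are then those of dimension at most one.

\begin{lemma}
$A$ is projectively simple.
\end{lemma}
\begin{proof}
Otherwise $M=\pi(A/J)$ is a curve for some ideal $J$. Let $S$ be a simple quotient of $M$. Left multiplication gives epimorphisms $A_j\otimes M(-j)\to M$. So all $S(j)$ with $j\ge0$ are quotients of $M$. They have different Hilbert polynomials, which is impossible.
\end{proof}

We use two results from \cite{RRZ}. First, $A\otimes K$ is projectively simple for every field extension $K/k$ \cite[Lemma 1.8]{RRZ}. Second, modulo finite dimensional modules $R$ is a shift of an invertible bimodule $\omega$ \cite[Theorem 0.5]{RRZ}. By (S3) and (S4) the shift is $[3]$. In particular $X$ is Cohen-Macaulay.

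We write $M\omega^j$ for $M\otimes\omega^{\otimes j}$ and $\omega^j$ for $\Oscr\omega^j$. Since $-\otimes\omega$ is an autoequivalence, $\omega^j$ is torsion-free of rank one and has finite projective dimension. For $M$ of finite projective dimension, Serre duality \cite[Theorem A.4]{DV} reads
\[
\Ext^i(M,N)\cong\Ext^{2-i}(N,M\omega)'.
\]
It is given by traces $\tr_M:\Ext^2(M,M\omega)\to k$. If $N$ also has finite projective dimension, naturality says that
\begin{equation}\label{trace}
\tr_M(g\circ f)=\tr_N((f\otimes\omega)\circ g)
\end{equation}
for $f\in\Ext^i(M,N)$ and $g\in\Ext^{2-i}(N,M\omega)$. We only use this for even $i$, where no sign occurs.

The spaces $\Omega^j_s=H^0(\omega^j(s))$ form a bigraded domain $\Omega$, with $\Omega^0_s=A_s$ for $s\gg0$. It lies in a bigraded division ring $\bigoplus_{j\in\ZZ}Qw^j$, where $w$ has bidegree $(s,j)=(0,1)$.

\section{A Bertini theorem}\label{secbertini}
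In this section we assume that $X$ is Cohen-Macaulay and satisfies
\begin{enumerate}
\item[(F)] for each $\mu$ there are only finitely many points of multiplicity $\mu$.
\end{enumerate}
Both conditions are left-right symmetric, and both hold if there are no points. We will state the results on one side and use them on both.

We put $L=L^{-1}=A$. If $X$ has no points we also allow $L=\Omega^1_{\ge n}$ and $L^{-1}=\Omega^{-1}_{\ge n}$, with $n$ so large that $LL^{-1}$ and $L^{-1}L$ lie in $A$. For $0\ne a\in L_m$ we define
\[
F_a=\pi(A/aL^{-1}),\qquad F_a^\circ=\pi(A/L^{-1}a).
\]
Then $\Hom(F_a,S)$ is the kernel of $a:H^0(S)\to H^0(S\otimes L(m))$.

\begin{lemma}\label{finite}
For $0\ne b\in A_1$ the curve $F=\pi(A/bA)$ has only finitely many simple quotients, up to isomorphism.
\end{lemma}
\begin{proof}
We first claim that $\dim\Hom(G,G')\le e(G)e(G')$ for curves $G,G'$ with $G'$ pure. The space $\Hom_\Cscr(G,G')$ is the union of the $\Hom(G_1,G')$, where $G/G_1$ has dimension zero. List the points as $P_1,P_2,\ldots$. Put $G^{(0)}=G$, and let $G^{(i)}$ be the common kernel of all maps from $G^{(i-1)}$ to $P_1,\ldots,P_i$. Every $G_1$ contains some $G^{(i)}$. So the $\Hom$-spaces of $\Cscr$ have countable dimension. As $k$ is uncountable and algebraically closed, the simple objects of $\Cscr$ have endomorphism ring $k$. The claim follows.

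Only quotients of dimension zero need attention. Suppose that $F$ maps onto a sum $T$ of $n$ distinct points, with kernel $F'$. Since $\Hom(F,T)$ and $\Ext^1(F,T)$ are the kernel and cokernel of $b:H^0(T)\to H^0(T(1))$, we have $\dim\Ext^1(F,T)\ge n$. Consider the exact sequence
\[
\Ext^1(F,F)\to\Ext^1(F,T)\to\Ext^2(F,F').
\]
By Lemma \ref{dual}(3) and the claim, the last term has dimension at most $e(F)^2$. So $n$ is bounded.
\end{proof}

\begin{lemma}\label{basefree}
Let $m\gg0$. For every simple object $S$ of dimension at most one, the $a\in L_m$ with $\Hom(F_a,S)=0$ form a dense open set.
\end{lemma}
\begin{proof}
Fix $0\ne b\in A_1$ and $0\ne a_0\in L_{m_0}$; if $L=A$ take $a_0=b$. Put $a=b^{m-m_0}a_0$. Then $F_a$ is filtered by nonpositive shifts of $\pi(A/bA)$ and $F_{a_0}$. So if $\Hom(F_a,S)\ne0$, then $H^0(S)\ne0$, and $S(j)$ is a quotient of $\pi(A/bA)$ or $F_{a_0}$ for some $j\ge0$. By Lemma \ref{finite}, Lemma \ref{dual}(1) and (F), this confines $S$ to a finite list which does not depend on $m$.

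For $S$ in this list, tensor the epimorphism of Lemma \ref{density} with $L$. We find that $L_m\to\Hom_k(H^0(S),H^0(S\otimes L(m)))$ is onto for $m\gg0$. The target contains injective maps.
\end{proof}

Choose a countable algebraically closed subfield $k_0\subset k$ over which $A$, $L$, $L^{-1}$ and their products are defined. A tuple of elements of $L_m$ is \emph{generic} if its coordinates are algebraically independent over $k_0$. Any countable set of dense open conditions can be met by a generic tuple. Generic tuples are conjugate under $\Aut(k/k_0)$, and this group permutes the isomorphism classes in $\coh(X)$.

\begin{lemma}\label{generic}
Let $m\gg0$ and let $(a,a')$ be a generic pair in $L_m$.
\begin{enumerate}
\item If $\dim T=0$ then $\Hom(F_a,T)=\Hom(T,F_a)=\Ext^1(T,F_a)=0$.
\item $H^0(F_a)=k$, and hence $\End(F_a)=k$.
\item $F_a$ and $F_{a'}$ have no common simple quotient.
\end{enumerate}
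\end{lemma}
\begin{proof}
(1) We may assume that $L=A$ and that $T=\pi T_0$ is a point. There are countably many points. So by Lemma \ref{basefree}, $a$ acts bijectively on $\underline P$ for every right or left point $P$. This gives the first vanishing.

The left module $E^i=\underline{\Ext}^i_A(T_0,A)$ is finitely generated, and $E^i_s=\Ext^i(T,\Oscr(s))$ for $s\gg0$ by \eqref{compare}. By (F), $T$ is periodic under shift. Hence $E^i$ has bounded Hilbert function, and $a$ acts bijectively on it in large degrees. The sequence $0\to\Oscr(-m)\to\Oscr\to F_a\to0$ now gives $\Ext^i(T,F_a(s))=0$ for $s\gg0$. By periodicity this holds for all $s$.

(2) We have $H^0(\Oscr)=k$, as it is a finite dimensional domain. Also $H^1(\pi L^{-1}(-m))=0$ for $m\gg0$, by the Cohen-Macaulay property or by Serre duality.

(3) By (1), $F_a$ has finitely many simple quotients. Lemma \ref{basefree} gives one generic pair with the required property, and all generic pairs are conjugate.
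\end{proof}

\begin{proposition}\label{bertini}
If $m\gg0$ and $a\in L_m$ is generic, then $F_a$ is simple.
\end{proposition}
\begin{proof}
Suppose that it is not.

\setcounter{step}{0}
\begin{step}
Take a generic pair $(a_0,a_1)$, and let $k_1$ be the field generated over $k_0$ by its coordinates. Choose $t_1,t_2,\ldots\in k$ algebraically independent over $k_1$, and put $c_i=a_0+t_ia_1$. The $c_i$ are conjugate under $\Aut(k/k_1)$, and each pair $(c_i,c_j)$ with $i\ne j$ is generic. By Lemma \ref{generic}, the simple quotients of the $F_{c_i}$ are curves, and they differ for different $i$. We conclude:
\begin{enumerate}
\item[$(*)$] There is no object $N$ of dimension at most one such that every $F_{c_i}$ has a nonzero quotient which is a subquotient of $N$. The same holds for the $F_{c_i}^\circ$.
\end{enumerate}
\end{step}

\begin{step}
By Lemma \ref{generic}, $F_{c_i}$ is not simple in $\Cscr$, and its endomorphism ring in $\Cscr$ is $k$. So its socle in $\Cscr$ is proper and nonzero. Let $I_i\supset c_iL^{-1}$ be the largest right ideal representing this socle. An automorphism of $k$ over $k_1$ which sends $t_1$ to $t_i$ sends $I_1$ to $I_i$. In particular $I_1$ is defined over $k_1(t_1)$. So it is generated by finitely many homogeneous elements $x_l\in A_{k_1}[t_1]$, where $A_{k_1}$ is the $k_1$-form of $A$.

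If $I_1$ contains a nonzero homogeneous $x\in A_{k_1}$, then so does every $I_i$, and $N=\pi(A/xA)$ contradicts $(*)$. Hence $I_1\cap A_{k_1}=0$.
\end{step}

\begin{step}
Let $U_d$ be the image of $\sum_{j\le d}t_1^jA_{k_1}$ in $A/c_1L^{-1}$. For $d\ge1$, the $A_{k_1}$-module $U_d/U_{d-1}$ is a quotient of the $k_1$-form of $A/a_1L^{-1}$. So $U_d/U_0$ has at most linear growth.

The $A_{k_1}$-module generated by the images of the $x_l$ lies in some $U_d$, and by Step 2 it meets $U_0$ trivially. Extending its scalars to $k$, we obtain a finitely generated $A$-module $N$ of at most linear growth which maps onto $I_1/c_1L^{-1}$. Since $N$ is defined over $k_1$, it maps onto every $I_i/c_iL^{-1}$.
\end{step}

\begin{step}
Put $W=L^{-1}\otimes_AQ$ and
\[
E=\underline{\Hom}_A(N,W/L^{-1})=\underline{\Ext}^1_A(N,L^{-1}).
\]
This is a finitely generated left module with $Q\otimes_AE=0$. So $\dim\pi E\le1$. The maps $N\to I_i/c_iL^{-1}\cong c_i^{-1}I_i/L^{-1}$ are elements $\xi_i\in E_{-m}$ which are killed by $L^{-1}c_i$. They define maps $F_{c_i}^\circ\to\pi E(-m)$.

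If such a map were zero, the image of $\xi_i$ would lie in $\tau^\circ(W/L^{-1})\subset R^1\tau^\circ(L^{-1})$. This module is right bounded by (S2), whereas the image of $\xi_i$ is not. So all these maps are nonzero, contradicting $(*)$. \qed
\end{step}
\def\qed{}\end{proof}

\section{Families of curves}
We keep the assumptions of \S\ref{secbertini}. A curve is \emph{admissible} if it is of the form $F_a$ or, when $X$ has no points, $F_a\omega^j$. Here $a$ is generic of large degree. An admissible curve $F$ is simple, and $\Ext^1(T,F)=0$ if $\dim T=0$.

Such an $F$ has a two term resolution by shifts of $\Oscr$ or of powers of $\omega$. Hence it has finite projective dimension, and $\Ext^i(F,G)=0$ if $i\ge3$ and $G$ is a curve. Moreover the Euler form $\chi(F,N(s))$ is a polynomial in $s$ of degree at most two, for every $N\in\coh(X)$.

\subsection{Chern classes}
A \emph{family of curves} over a variety $B$ is a locally finitely generated graded $A\otimes\Oscr_B$-module $\GG$, flat over $B$, whose fibres define curves $G_b\in\coh(X)$.

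\begin{proposition}\label{chern}
Let $F$ be admissible, and let $\GG$ be a family of curves over a smooth projective variety $B$.
\begin{enumerate}
\item For each $s$ there is a complex $C_s$ of vector bundles on $B$, in degrees $0,1,2$, whose fibre at $b$ has cohomology $\Ext^i(F,G_b(s))$.
\item Assume that $\chi(F,G_b(s))=-r$ does not depend on $s$. Assume also that for $s\gg0$ we have $\Hom(F,G_b(s))=\Ext^2(F,G_b(s))=0$ for all $b$. Then $c_i(-C_0)$ is numerically trivial for $i>r$.
\end{enumerate}
\end{proposition}
\begin{proof}
(1) By (S1), $\GG$ has locally a resolution by finitely generated free modules. This restricts to a resolution of each fibre. By (S2) it follows that there is an $n$ such that all fibres are $n$-regular.

Write $F=\pi M$, and let $P_\bullet$ be a minimal free resolution of $M_{\ge l}$ with $l\ge n-s$. Then $\Hom_A(P_\bullet,\GG(s))$ is a complex of vector bundles. By \eqref{compare} its fibres have the required cohomology, so they are exact in degrees $\ge3$. The differentials starting in degrees $\ge2$ therefore have constant rank, and we may truncate. Increasing $l$ does not change the result up to quasi-isomorphism, as one checks on the fibres.

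(2) Let $\Wscr$ be a vector bundle on $B$, and put $N^q=\bigoplus_jH^q(B,\GG_j\otimes\Wscr)$. These $A$-modules are finitely generated. To see this, use (S1) to resolve $\GG\otimes\Wscr$ by finite sums of modules $A(-j)\otimes\Oscr_B(-i)$. For large $l$, the hypercohomology spectral sequence of $C_s\otimes\Wscr$ has $E_2^{pq}=\Ext^p(F,\pi N^q(s))$. Thus
\[
\chi(B,C_s\otimes\Wscr)=\sum_q(-1)^q\chi(F,\pi N^q(s))
\]
is a polynomial in $s$ of degree at most two.

The classes $\ch(\Wscr)\operatorname{td}(B)$ span the rational Chow ring. So by Riemann-Roch, $\ch(C_s)$ is a polynomial in $s$ with coefficients in the rational Chow ring modulo numerical equivalence. Hence the same is true for $c_i(-C_s)$. For $s\gg0$, the complex $C_s[1]$ is quasi-isomorphic to a vector bundle of rank $r$. So for $i>r$ this polynomial vanishes identically.
\end{proof}

\subsection{Deformations of a simple curve}\label{deform}
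Let $\Lambda$ be $A$, or a graded algebra containing $A$ and finite over it on both sides. Let $F$ be a simple curve over $\Lambda$. Choose $n$ such that $H^1(F(s))=0$ for $s\ge n$ and $V=H^0(F(n))\ne0$. By Lemma \ref{density} there is $n'\ge n$ such that every nonzero $v\in V$ induces a surjection
\[
\Lambda(-n)_{\ge n'}\to\underline F_{\ge n'}.
\]
Let $\Hscr$ be the Hilbert scheme containing these quotients, and let $G_b$ be the curve defined by $b\in\Hscr$. We get an injective morphism $\PP(V)\to\Hscr$. By the choice of $n'$, its image is
\[
Z=\{b\mid G_b\cong F\}.
\]
Let $K$ be the kernel at a point $v$ of $Z$. By \eqref{compare} there is an exact sequence
\begin{equation}\label{tangent}
0\to V/kv\to\Hom_\Lambda(K,\underline F_{\ge n'})\to\Ext^1(F,F)\to0,
\end{equation}
and $\Ext^i_\Lambda(K,\underline F_{\ge n'})=\Ext^{i+1}(F,F)$ for $i\ge1$.

Suppose that $\Hscr$ is smooth along $Z$. Then $Z$ lies on a single irreducible component $\Hscr'$, and its normal spaces are $\Ext^1(F,F)$. In that case we choose a resolution $B\to\Hscr'$ which is an isomorphism near $Z$, and we pull back the universal family to $B$.

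\begin{proposition}\label{key}
Let $F$ be admissible, and assume that $\chi(F,F(s))$ does not depend on $s$. Then the following cannot hold both for $s=0$ and for all $s\gg0$.
\begin{enumerate}
\item[$(\dagger)$] Every curve $G$ with $P_G=P_F$ and $\Ext^2(F,G(s))\ne0$ has a nonzero subobject $T$ of dimension zero with $\Ext^1(T,G/T)=0$.
\end{enumerate}
\end{proposition}
\begin{proof}
Suppose that it does, and put $r=-\chi(F,F)$. Taking $G=F$ gives $\Ext^2(F,F)=0$. So $\Hscr$ is smooth along $Z$, and $Z$ has codimension $r+1$ in $B$.

We claim that no $G_b$ with $b\in\Hscr'$ has a subobject $T$ as in $(\dagger)$. Otherwise, truncate the universal family in a large degree, and consider its relative Hilbert scheme over $\Hscr'$ at the quotient $G_b/T$. By \eqref{compare} the obstruction space is $\Ext^1(T,G_b/T)=0$. So this projective $\Hscr'$-scheme is smooth over $\Hscr'$ at that point, and hence it maps onto $\Hscr'$. Then $F$ has a quotient with Hilbert polynomial $P_F-e(T)$, contradicting its simplicity. It follows that $\Ext^2(F,G_b(s))=0$ for all $b\in B$, when $s=0$ or $s\gg0$.

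A nonzero map $F\to G_b(s)$ is injective, and its cokernel is zero or of dimension zero. So it splits. This makes $F(-s)$ a quotient of $\Oscr(-n)$, which by Lemma \ref{dual}(1) is impossible for $s\gg0$. Proposition \ref{chern} now shows that $c_{r+1}(-C_0)$ is numerically trivial.

On the other hand, $C_0$ may be truncated to a map of vector bundles $E^0\to E^1$ whose ranks differ by $r$. This map fails to be injective exactly where $\Hom(F,G_b)\ne0$, that is, on $Z$. Since $Z$ has the expected codimension $r+1$, the Thom-Porteous formula \cite[Theorem 14.4]{Fu} shows that $c_{r+1}(E^1-E^0)$ is a positive multiple of $[Z]$. As $B$ is projective, this is a contradiction.
\end{proof}

\section{Surfaces of nonzero canonical degree}
\begin{proof}[Proof of Theorem \ref{curve}]
By Lemma \ref{ideal} it suffices to show that (F) fails. Suppose that it holds. Take $L=A$, and let $F=F_a$ be admissible with $a\in A_m$. We have
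\[
P_F(j)=2\alpha mj-\alpha m^2+\beta m,\qquad\chi(F,F(s))=-2\alpha m^2.
\]
Let $G$ be a curve with $P_G=P_F$ and $\Ext^2(F,G(s))\ne0$. Let $T$ be its largest subobject of dimension zero, and put $G_0=G/T$.

Lemma \ref{dual}(3) provides a nonzero map $F_a^\circ\to G_0^\vee(-m-s)$. It is injective because $F_a^\circ$ is simple. Both sides have the same multiplicity, so it splits by Lemma \ref{generic}(1). Since $G_0^\vee$ is pure, the map is an isomorphism. Comparing Hilbert polynomials, we find
\[
P_T=P_F(j)+P_F(m+s-j)=2m(\alpha s+\beta).
\]
So $T\ne0$ if $s=0$ or $s\gg0$. Furthermore
\[
\Ext^1(T,G_0)=\Hom(G_0^\vee,\DD T)=\Hom(F_a^\circ(m+s),\DD T)=0.
\]
Thus $(\dagger)$ holds for $s=0$ and for $s\gg0$, contradicting Proposition \ref{key}.
\end{proof}

\section{The existence of a point}
In this section we assume that $X$ has no points, and we derive a contradiction. We use the notation of \S\ref{nopoints}.

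\subsection{The canonical bimodule is numerically trivial}
\begin{lemma}\label{numtriv}
Every $\omega^j$ has Hilbert polynomial $h$.
\end{lemma}
\begin{proof}
Write $P_{\omega^j}(s)=\alpha s^2+\beta_js+\gamma_j$. Serre duality gives $\beta_1=-\beta_0$ and $\gamma_1=\gamma_0$.

Let $F=F_a\omega^j$ be admissible, and suppose that all the $F_a\omega^i$ have the same multiplicity. The resolution of $F$ then shows that $\chi(F,F(s))$ is constant. If $P_G=P_F$ and $\Ext^2(F,G(s))\ne0$, then $G(s)$ maps onto the simple curve $F\omega$. As there are no points, this map is an isomorphism. If $P_{F\omega}\ne P_F$, this can happen neither for $s=0$ nor for $s\gg0$, so $(\dagger)$ holds vacuously. By Proposition \ref{key} we conclude that $P_{F\omega}=P_F$.

First take $a\in A_m$. Then $F_a\omega^j$ has Hilbert polynomial $P_{\omega^j}(s)-P_{\omega^j}(s-m)$ and multiplicity $2\alpha m$. So $\beta_j$ does not depend on $j$, and therefore $\beta_j=0$.

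Next take $a\in\Omega^1_m$. Now the Hilbert polynomial is $P_{\omega^j}(s)-P_{\omega^{j-1}}(s-m)$, and the multiplicity is again $2\alpha m$. So $\gamma_j-\gamma_{j-1}$ does not depend on $j$, and therefore it is zero.
\end{proof}

\subsection{The canonical bimodule has finite order}
\begin{lemma}\label{centre}
The centre of $D$ is $k$.
\end{lemma}
\begin{proof}
Let $z$ be central and not scalar, and put $I=\{x\in A\mid zx\in A\}$. Fix $m\gg0$. The element $z'=a^{-1}za$ does not depend on $0\ne a\in A_m$. Put $I'=\{x\in A\mid z'x\in A\}$. Choose a generic $a$ such that $F_a$ is not a subquotient of $\pi(A/I')(-m)$. This is possible by Lemma \ref{generic}(3). Since $m$ is large, $e(F_a)>e(\pi(A/I))$.

The natural map $\pi I\to F_a$ is then surjective, with kernel $\pi(I\cap aA)$. The map $\pi I\to F_a$ induced by $z$ kills $\pi(aI')$. By the choice of $a$, it also kills $\pi(I\cap aA)$. So $z$ induces an endomorphism of $F_a$, which is a scalar $\lambda$. Hence $F_a$ is a quotient of $\pi(A/(z-\lambda)I)$. The latter has the same Hilbert polynomial as $\pi(A/I)$, a contradiction.
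\end{proof}

\begin{proposition}\label{torsion}
For some $\nu>0$ there is a nonzero $\theta\in Dw^\nu$ which centralizes $D$.
\end{proposition}
\begin{proof}
\setcounter{step}{0}
\begin{step}
For $s>0$ we have $H^2(\omega^j(s))'=\Hom(\omega^j(s),\omega)=0$, by Lemma \ref{numtriv}. So $\dim\Omega^j_s\ge h(s)$. Fix a large $s_0$. For each $j>0$ choose nonzero elements $u_j\in\Omega^j_{s_0}$ and $u_j'\in\Omega^{-j}_{s_0}$. Put
\[
p_j=u_ju_j'\in A_{2s_0},\qquad\phi_j(x)=u_jxu_j^{-1}\quad(x\in Q).
\]
Then $\phi_j(A)p_j=u_jAu_j'\subset A$ and $p_jA=\phi_j(u_j'Au_j)\subset\phi_j(A)$.
\end{step}

\begin{step}
Fix a nonprincipal ultrafilter on the indices $j$. Let $\hat k$ be the ultrapower of $k$, and let $\hat Q$ be the degreewise ultrapower of $Q$. This is a graded division ring containing $Q$ and $A\otimes\hat k$. The $\phi_j$ and $p_j$ define a $\hat k$-linear automorphism $\phi$ of $\hat Q$ and an element $p\in A_{2s_0}\otimes\hat k$.

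Let $K\subset\hat k$ be a finitely generated transcendental extension of $k$ which contains the coordinates of $p$ and of $\phi(A_1)p$. Put $A_K=A\otimes K$, and let $Q_K$ be its graded quotient ring. Then $\phi(A_K)\subset Q_K$. As $Q_K$ and $\hat k$ are linearly disjoint over $K$, Step 1 yields
\begin{equation}\label{sandwich}
\phi(A)p\subset A_K,\qquad pA\subset\phi(A_K).
\end{equation}
\end{step}

\begin{step}
Let $Y$ be a smooth projective model of $K/k$, with a fixed very ample divisor. For a prime divisor $y$ on $Y$ and a homogeneous $x\in A_K$, let $v_y(x)$ be the least order of a coordinate of $x$ along $y$. Since $A\otimes k(y)$ is a domain, $v_y$ extends to a valuation on the homogeneous elements of $Q_K$. Put $\delta(x)=\sum_yv_y(x)\deg y$. Then $\delta(xx')=\delta(x)+\delta(x')$. Moreover $\delta\le0$ on $A_K$, and $\delta=0$ on $A$.

Let $d_y$ be the minimum of $v_y\circ\phi$ on $A_1$. It is zero for almost all $y$. We claim that
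\begin{equation}\label{val}
v_y(\phi(x))=v_y(x)+sd_y\qquad(x\in(A_K)_s).
\end{equation}
Let $\varpi$ be a uniformizer at $y$. The map $x\mapsto\varpi^{-sd_y}\phi(x)$ induces a homomorphism from $A\otimes k(y)$ to the graded residue ring of $v_y$, which is a domain. This homomorphism is nonzero in degree one, so its image is infinite dimensional. Since $A\otimes k(y)$ is projectively simple, it is injective. This proves \eqref{val}.
\end{step}

\begin{step}
Put $d=\sum_yd_y\deg y$. For $0\ne x\in A_s$ write $px=\phi(x')$ with $x'\in A_K$, using \eqref{sandwich}. By \eqref{val},
\[
\delta(p)=\delta(x')+(s+2s_0)d\le(s+2s_0)d.
\]
This holds for all $s$, so $d\ge0$.

The coordinates of the elements of $\phi(A_i)p$ are sections of the divisor $-\sum_y(id_y+v_y(p))y$, whose degree is at most $-\delta(p)$. The dimension of a linear system on $Y$ is bounded in terms of its degree, as one sees by cutting with hyperplanes. Hence the right $Q$-modules $V_i=\phi(A_i)pQ$ have bounded rank.

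For $0\neq x\in A_s$ we have $\phi(x)V_i\subset V_{i+s}$. So the ranks are nondecreasing, and for $i\gg0$ all these inclusions are equalities. Thus $V_i$ is stable under $\phi(x^{-1}x')$ for $x,x'\in A_s$. Its part $V$ of degree zero is therefore a $\phi(D)$-$D$-bimodule, of finite positive dimension on the right.
\end{step}

\begin{step}
Choose a right basis $(e_l)$ of $V$, and write $\phi(x)e_l=\sum_{l'}e_{l'}c_{l'l}(x)$ for $x\in D$. Represent $e_l$ by a sequence $(e_{l,j})_j$ in $D$. For almost all $j$ we have $e_{1,j}\ne0$ and
\[
\phi_j(x)e_{l,j}=\sum_{l'}e_{l',j}c_{l'l}(x)
\]
for $x$ in a finite generating set of the division algebra $D$, and hence for all $x\in D$. For these $j$, the simple bimodule ${}_{\phi_j}D$ is a quotient of $V$.

Since $V$ has finite length, ${}_{\phi_j}D\cong{}_{\phi_{j'}}D$ for some $j<j'$. So $\theta=u_j^{-1}xu_{j'}$ centralizes $D$ for a suitable nonzero $x\in D$. It lies in $Dw^{j'-j}$. \qed
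\end{step}
\def\qed{}\end{proof}

From now on $\nu$ is minimal with the property in Proposition \ref{torsion}.

\begin{lemma}\label{cover}
We may assume that $\theta$ is a central unit of $\Omega$. If $a\in A_m$ is generic and $m\gg0$, then the curves $F_a\omega^j$ with $0\le j<\nu$ are pairwise nonisomorphic.
\end{lemma}
\begin{proof}
By Lemma \ref{centre}, conjugation by $\theta$ acts on $Q_s$ as $c^s$ for some scalar $c$. Twisting $\omega$ by a scalar automorphism of $A$ does not change the functor $-\otimes\omega$, up to isomorphism. So we may assume that $c=1$. Then $\theta^{-1}\Omega^\nu\subset Q$ is an $A$-bimodule, and it meets $A$ in a nonzero ideal. By projective simplicity and Lemma \ref{numtriv}, it equals $A$ in large degrees. So $\theta$ lies in $\Omega^\nu_0$, and it defines a natural isomorphism $\theta_M:M\to M\omega^\nu$.

Since $\End(\omega)=k$, there is a scalar $\zeta$ with $\theta_{M\omega}=\zeta(\theta_M\otimes\omega)$ for all $M$. We must show that $\zeta=1$. Take $\xi\in\Ext^2(\Oscr,\omega)$ with nonzero trace. By \eqref{trace} with $f=\xi$ and $g$ the identity, the trace is invariant under $-\otimes\omega$. On the other hand,
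\[
\xi\otimes\omega^\nu=\zeta\,(\theta_\Oscr\otimes\omega)\circ\xi\circ\theta_\Oscr^{-1},
\]
and by \eqref{trace} this has trace $\zeta\tr(\xi)$. So $\zeta=1$.

Now suppose that $F_a\omega^j\cong F_a$ with $0<j<\nu$. Since $H^1(\omega^j(-m))=0$, the section of $F_a$ lifts to a nonzero $u\in H^0(\omega^j)$. By Lemma \ref{numtriv}, $u:\Oscr\to\omega^j$ is an isomorphism, so $u$ is unique up to a scalar. Then $F_a\cong F_a\omega^j\cong F_{u^{-1}au}$, and Lemma \ref{generic}(2) gives $u^{-1}au\in ka$. This holds for all generic $a$, so conjugation by $u$ is a scalar on $A_m$. Hence $u$ centralizes $D$, contradicting the minimality of $\nu$.
\end{proof}

\subsection{The canonical cover}
Put $\Lambda=\Omega_{\ge0}/(\theta-1)$, graded by $s$, and $\tilde X=\Proj\Lambda$. The algebra $\Lambda$ is finite over $A$ on both sides. An object of $\coh(\tilde X)$ is an object $G\in\coh(X)$ together with an isomorphism $\varphi:G\omega\to G$ whose $\nu$-th iterate is $\theta_G^{-1}$. The groups $\Ext^i_{\tilde X}$ are the invariants of $\ZZ/\nu$ in the groups $\Ext^i_X$.

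If $G$ has finite projective dimension, then \eqref{trace} shows that the functional $\xi\mapsto\tr_G(\varphi^{-1}\xi)$ on $\Ext^2_X(G,G)$ is invariant. So Serre duality gives natural perfect pairings
\begin{equation}\label{cy}
\Ext^i_{\tilde X}(G,G')\times\Ext^{2-i}_{\tilde X}(G',G)\to k.
\end{equation}

Fix a generic $a\in A_m$, with $m$ large and even. Put $F=F_a$ and
\[
\tilde F=F\otimes_A\Lambda=\bigoplus_{0\le j<\nu}F\omega^j.
\]
By Lemma \ref{cover}, $\tilde F$ is simple in $\coh(\tilde X)$. By adjunction $\Ext^i_{\tilde X}(\tilde F,-)=\Ext^i_X(F,-)$. The integer $r=-\chi(F,\tilde F(s))=2\alpha m^2\nu$ is even and does not depend on $s$. By \eqref{cy}, the spaces $\Ext^i_{\tilde X}(\tilde F,\tilde F)$ have dimensions $1,r+2,1$ for $i=0,1,2$. Let $Z\subset\Hscr$ be as in \S\ref{deform}, formed with $\Lambda$ and $\tilde F$.

\begin{lemma}\label{smooth}
$\Hscr$ is smooth along $Z$.
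\end{lemma}
\begin{proof}
Put $S=k[t]/(t^l)$. By the $T^1$-lifting theorem of Ran and Kawamata \cite{Ka}, it suffices to show that the cotangent sheaf of $\Hscr$ pulls back to a free module under every map $\operatorname{Spec}S\to\Hscr$ centred on $Z$.

Such a map is an $S$-flat quotient $G$ with an $S$-flat kernel $K$. The complex of free $S$-modules $R\Hom_{\Lambda\otimes S}(K,G)$ has, modulo $t$, cohomology only in degrees $0$ and $1$, and the latter is one dimensional. So it is equivalent to a complex $S^p\to S$. The pullback of the cotangent sheaf is the cokernel of the transposed map. It therefore suffices to show that $\Ext^1_{\Lambda\otimes S}(K,G)$ has dimension at least $l$.

Put $G'=\Hom_k(S,G)\cong G\otimes_kS$. Let $t_1$ and $t_2$ be the actions of $t$ through $G$ and through $S$, and regard $G'$ as an $S$-module via $t_2$. There is an exact sequence
\[
G'\xrightarrow{t_1-t_2}G'\to G\to0.
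\]
Its terms and kernels are iterated extensions of $\underline{\tilde F}_{\ge n'}$, on which $\Ext^2_{\Lambda\otimes S}(K,-)$ vanishes. So $\Ext^1_{\Lambda\otimes S}(K,G)$ is the cokernel of $t_1-t_2$ on
\[
\Ext^1_{\Lambda\otimes S}(K,G')=\Ext^1_\Lambda(K,G)=\Ext^2_{\tilde X}(\pi G,\pi G).
\]
On the last space, $t_1$ and $t_2$ act by composition with $t$ on the two sides. By \eqref{cy}, the dual of the cokernel is the centralizer of $t$ in $\End_{\tilde X}(\pi G)$. This centralizer contains $S$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
We continue to assume that $X$ has no points. By Lemma \ref{smooth}, the construction in \S\ref{deform} gives a smooth projective variety $B$, in which $Z$ has even codimension $d=r+2$. After cutting with general hyperplanes, we may assume that $\dim B=d$ and that $Z$ is a finite nonempty set. At each point of $Z$ the tangent space of $B$ is identified with $\Ext^1_{\tilde X}(\tilde F,\tilde F)$.

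Since $\tilde F$ is simple and there are no points, a nonzero map between $\tilde F$ and $G_b(s)$, in either direction, is an isomorphism. By \eqref{cy}, $\Hom(F,G_b(s))$ and $\Ext^2(F,G_b(s))$ therefore vanish unless $s=0$ and $b\in Z$. Proposition \ref{chern} yields $\int_Bc_d(-C_0)=0$.

We now compute this number directly, following Markman \cite{Ma}. Write $C_0$ as $E^0\to E^1\to E^2$. Near a point of $Z$ it is the sum of a split exact complex and a complex $\Oscr_B\to\Oscr_B^d\to\Oscr_B$. The linear parts of these two maps are given by composition with $\Ext^1_{\tilde X}(\tilde F,\tilde F)$. By \eqref{cy}, the entries of either map form a system of local coordinates.

Blow up $Z$, and let $\Delta$ be the exceptional divisor. On the blowup, the saturation of $E^0$ in $E^1$ is a subbundle of class $E^0+\Oscr(\Delta)-\Oscr$. The image of $E^1$ in $E^2$ is a bundle of class $E^2+\Oscr(-\Delta)-\Oscr$. Hence
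\[
-C_0=W+\Oscr(\Delta)+\Oscr(-\Delta)-2\Oscr,
\]
where $W$ is a vector bundle of rank $d-2$. Thus $c(-C_0)=c(W)(1-\Delta^2)$.

Each component of $\Delta$ is a $\PP^{d-1}$, on which $C_0$ has trivial Chern classes and $\Delta$ restricts to minus the hyperplane class $H$. So $c(W)$ restricts to $(1-H^2)^{-1}$. Since $d$ is even, we obtain
\[
\int_Bc_d(-C_0)=-\int\Delta^2c_{d-2}(W)=\int_\Delta H^{d-1}=|Z|>0.
\]
This contradiction shows that $X$ has a point.
\end{proof}

\begin{proof}[Proof of Corollary \ref{simple}]
By Theorem \ref{main}, Lemma \ref{ideal} applies for some $\mu$. The ideal $J$ has infinite codimension, so it is zero. Hence $D$ is finite over its centre.
\end{proof}

\begin{thebibliography}{99}
\bibitem{Ar} M.~Artin, \emph{Some problems on three-dimensional graded domains}, Representation theory and algebraic geometry, London Math. Soc. Lecture Note Ser. 238, Cambridge Univ. Press, 1997, 1--19.
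\bibitem{AS1} M.~Artin and J.~T. Stafford, \emph{Noncommutative graded domains with quadratic growth}, Invent. Math. 122 (1995), 231--276.
\bibitem{AS2} M.~Artin and J.~T. Stafford, \emph{Semiprime graded algebras of dimension two}, J. Algebra 227 (2000), 68--123.
\bibitem{ATV} M.~Artin, J.~Tate and M.~Van den Bergh, \emph{Some algebras associated to automorphisms of elliptic curves}, The Grothendieck Festschrift I, Birkh\"auser, 1990, 33--85.
\bibitem{AZ1} M.~Artin and J.~J. Zhang, \emph{Noncommutative projective schemes}, Adv. Math. 109 (1994), 228--287.
\bibitem{AZ2} M.~Artin and J.~J. Zhang, \emph{Abstract Hilbert schemes}, Algebr. Represent. Theory 4 (2001), 305--394.
\bibitem{BL} J.~Bernstein and V.~Lunts, \emph{On non-holonomic irreducible $D$-modules}, Invent. Math. 94 (1988), 223--243.
\bibitem{Ch} D.~Chan, \emph{Twisted rings and moduli stacks of ``fat'' point modules in non-commutative projective geometry}, Adv. Math. 229 (2012), 2184--2209.
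\bibitem{CN} D.~Chan and A.~Nyman, \emph{Non-commutative Mori contractions and $\PP^1$-bundles}, Adv. Math. 245 (2013), 327--381.
\bibitem{DV} K.~De Naeghel and M.~Van den Bergh, \emph{Ideal classes of three dimensional Sklyanin algebras}, J. Algebra 276 (2004), 515--551.
\bibitem{ES} G.~Ellingsrud and S.~A. Str\o mme, \emph{Towards the Chow ring of the Hilbert scheme of $\PP^2$}, J. Reine Angew. Math. 441 (1993), 33--44.
\bibitem{Fu} W.~Fulton, \emph{Intersection theory}, second edition, Springer, 1998.
\bibitem{Ka} Y.~Kawamata, \emph{Unobstructed deformations. A remark on a paper of Z.~Ran}, J. Algebraic Geom. 1 (1992), 183--190.
\bibitem{Ma} E.~Markman, \emph{Generators of the cohomology ring of moduli spaces of sheaves on symplectic surfaces}, J. Reine Angew. Math. 544 (2002), 61--82.
\bibitem{Mu} S.~Mukai, \emph{Symplectic structure of the moduli space of sheaves on an abelian or K3 surface}, Invent. Math. 77 (1984), 101--116.
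\bibitem{NS} T.~A. Nevins and J.~T. Stafford, \emph{Sklyanin algebras and Hilbert schemes of points}, Adv. Math. 210 (2007), 405--478.
\bibitem{RRZ} Z.~Reichstein, D.~Rogalski and J.~J. Zhang, \emph{Projectively simple rings}, Adv. Math. 203 (2006), 365--407.
\bibitem{RZ} D.~Rogalski and J.~J. Zhang, \emph{Canonical maps to twisted rings}, Math. Z. 259 (2008), 433--455.
\bibitem{SV} J.~T. Stafford and M.~Van den Bergh, \emph{Noncommutative curves and noncommutative surfaces}, Bull. Amer. Math. Soc. 38 (2001), 171--216.
\bibitem{VdB1} M.~Van den Bergh, \emph{Existence theorems for dualizing complexes over non-commutative graded and filtered rings}, J. Algebra 195 (1997), 662--679.
\bibitem{VdB2} M.~Van den Bergh, \emph{Blowing up of non-commutative smooth surfaces}, Mem. Amer. Math. Soc. 154 (2001), no.~734.
\bibitem{YZ} A.~Yekutieli and J.~J. Zhang, \emph{Rings with Auslander dualizing complexes}, J. Algebra 213 (1999), 1--51.
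\end{thebibliography}

\end{document}
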